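\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qab}{\QQ^{\mathrm{ab}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Seven Galois groups for polynomials of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
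We show that only seven Galois groups occur for irreducible integer polynomials of degree $n$ and bounded height, once one sets aside polynomials in $X^e$ and $e^{o(n)}$ further exceptions. This gives an asymptotic formula for the probability that a random polynomial has a transitive Galois group other than $A_n$ and $S_n$. For coefficients uniform in $\{1,\ldots,L\}$, $L\ge2$, and even $n$, this probability is $(1+o(1))L^{-n/2}$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\ZZ[X]$ have degree $n$, and let $G_f\le S_n$ be its Galois group over $\QQ$. A guiding principle of probabilistic Galois theory is that $G_f$ is nearly always as large as the visible symmetries of $f$ allow. The quantitative problem, which goes back to van der Waerden, is to find how often $G_f$ is small and which polynomials are responsible.

In the \emph{large box model}, $n$ is fixed and the coefficients of a monic $f$ range over $[-H,H]$ with $H\to\infty$. Bhargava \cite{Bh} proved that $\PP(G_f\ne S_n)=O(1/H)$, which is the order of the contribution of the reducible polynomials. Irreducible polynomials with a small group are much rarer. Ben-Porath \cite{BP} recently bounded their number by $O_n(H^{\lceil n/2\rceil+1})$ for $n\ge 6$, roughly the square root of the size of the box.

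This paper concerns the \emph{restricted coefficients model}. Here
\begin{equation}\label{eq:model}
f=X^n+\sum_{i=0}^{n-1}\zeta_iX^i,
\end{equation}
the $\zeta_i$ are independent and uniform in a fixed finite set $\mA\subset\ZZ$, and $n\to\infty$. Following work of Konyagin \cite{Ko}, Bary-Soroker and Kozma \cite{BK} proved that $f$ is irreducible with probability tending to $1$ if $\mA=\{1,\ldots,L\}$ and $L$ has four distinct prime factors. For every $L\ge2$ they also proved that the probability of the event
\[
\mT=\{f\text{ is irreducible and }G_f\ne A_n,S_n\}
\]
tends to $0$. Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} extended both results, with the bound $\PP(\mT)=O(n^{-c})$ for a wide class of distributions. Assuming the Riemann hypothesis for Dedekind zeta functions, Breuillard and Varj\'u \cite{BV} treated every $\mA$ and obtained $\PP(\mT)=O(e^{-c\sqrt n/\log n})$. More recently, Kogler \cite{Kog} proved irreducibility for $\mA=\{0,1\}$ unconditionally, and Blachar, Breuillard and Kozma \cite{BBK} showed that $\PP(G_f=A_n)=O(1/\log n)$ when $|\mA|>e^{12}$.

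Our first result gives the exact asymptotics of $\PP(\mT)$.

\begin{theorem}\label{thm:prob}
Let $\mA$ be a set of $L\ge2$ integers with $1\in\mA$, and let $f$ be as in \eqref{eq:model}. As $n\to\infty$ through even values,
\[
\PP(\mT)=(c_\mA+o(1))\,L^{-n/2},\qquad
c_\mA=1+\mathbf 1_{\mA=-\mA}+\Big(1-\frac1L\Big)\mathbf 1_{0\in\mA}.
\]
For odd $n$ we have $\PP(\mT)\le L^{-2n/3+o(n)}$, and if $0\notin\mA$ then $\PP(\mT)\le L^{-n+o(n)}$.
\end{theorem}

Thus $c_\mA=1$ for $\{1,\ldots,L\}$, $c_\mA=3/2$ for $\{0,1\}$ and $c_\mA=2$ for $\{\pm1\}$. In the last case we can also remove $A_n$, for half of the even degrees.

\begin{corollary}\label{cor:pm}
Let $\mA=\{\pm1\}$. As $n\to\infty$ with $n\equiv2,4\pmod 8$,
\[
\PP(f\text{ is irreducible and }G_f\ne S_n)=(2+o(1))\,2^{-n/2}.
\]
\end{corollary}

The three terms of $c_\mA$ come from three symmetries. For $\eps=\pm1$, call $f=\sum a_iX^i$ of degree $n=2m$ \emph{$\eps$-reciprocal} if $a_{m-i}=\eps^ia_{m+i}$ for all $i$. These are the reciprocal and the skew-reciprocal polynomials. If such an $f$ is irreducible and $n>2$, its roots come in pairs $\{\theta,\eps/\theta\}$, so $G_f$ lies in the hyperoctahedral group $B_m=C_2\wr S_m$. The third symmetry is that $f$ is a polynomial in $X^2$.

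Theorem~\ref{thm:prob} rests on a statement with no randomness in it. The \emph{height} of a polynomial is the largest absolute value of a coefficient, and $B_m'$ denotes the commutator subgroup of $B_m$, which has index $4$.

\begin{theorem}\label{thm:count}
There is an absolute constant $C$ such that, for large $n$, all but
\[
\exp\Big(Cn\frac{(\log\log n)^2}{\log n}\Big)
\]
of the irreducible $f\in\ZZ[X]$ of degree $n$ and height at most $n^{1/10}$ satisfy one of the following:
\begin{enumerate}[\rm(i)]
\item $G_f$ is $A_n$ or $S_n$;
\item $f$ is $\eps$-reciprocal for some $\eps=\pm1$, and $B_{n/2}'\le G_f\le B_{n/2}$;
\item $f$ is a polynomial in $X^e$ for some $e\ge2$.
\end{enumerate}
\end{theorem}

Cases (i) and (ii) list the seven groups of the title. For random reciprocal polynomials, Hokken and Koukoulopoulos \cite{HK} obtained a group as in (ii) with probability $1-O(n^{-c})$, under Fourier-analytic conditions on the coefficients. Theorem~\ref{thm:count} applies to any random model of bounded height whose atoms are exponentially small, with no independence required.

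The exceptions in Theorem~\ref{thm:count} can be described. Write $M(f)$ for the Mahler measure.

\begin{theorem}\label{thm:structure}
There is an absolute constant $C$ with the following property. Let $f\in\ZZ[X]$ be irreducible, of large degree $n$, with $M(f)\le n$, and let $\theta$ be a root of $f$. Then one of {\rm(i)--(iii)} holds, or
\begin{enumerate}[\rm(i)]\setcounter{enumi}{3}
\item $\QQ(\theta)$ has a subfield whose degree over $\QQ$ lies in $[2,(\log n)^C]$.
\end{enumerate}
\end{theorem}

For example, if $n$ is a large prime, then \emph{every} irreducible polynomial of degree $n$ and bounded height, other than a binomial, has group $A_n$ or $S_n$.

The papers \cite{BK,BKK,BV,HK} obtain large Galois groups from reductions modulo primes. We use heights instead. The roots of $f$ have very small Weil height, so by a theorem of Amoroso and David \cite{AD} a few multiplicatively independent roots generate a field of nearly maximal degree. The classification of finite simple groups then yields Theorem~\ref{thm:structure}. Applying \cite{AD} to conjugates goes back to that paper, and Amoroso and Masser \cite{AM} combined it with the action of $G_f$ on the multiplicative span of the roots.

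In case (iv), $f$ has a factor over the subfield whose Mahler measure is, on average over its conjugates, about $n^{1/4}$ or less. We show that there are only $e^{o(n)}$ such factors. The bound of Dubickas and Konyagin \cite{DK} for the number of polynomials of given measure is exponential in the degree and would not suffice. The same count shows that $f$ is irreducible with high probability in each symmetric family, which gives the lower bound in Theorem~\ref{thm:prob}. It also shows that \eqref{eq:model}, conditioned on $\zeta_0\ne0$, is irreducible with high probability for every $\mA$ with at least two elements.

Section~\ref{sec:gen} collects the known results that we use. Theorem~\ref{thm:structure} is proved in \S\ref{sec:roots}, and the other results in \S\ref{sec:count}. We do not separate $A_n$ from $S_n$ in general, and \S\ref{sec:rem} discusses what remains open.

\section{Generalities}\label{sec:gen}

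\subsection{Properties of heights}
If $f=a\prod(X-\theta_i)$, then $M(f)=|a|\prod\max(1,|\theta_i|)$. The measure is multiplicative, it is at least $1$ on nonzero integer polynomials, and $M(f)\le H\sqrt{n+1}$ if $f$ has degree at most $n$ and height at most $H$. If $f\in\ZZ[X]$ is irreducible of degree $n$, its roots have absolute logarithmic Weil height $h(\theta)\le(\log M(f))/n$. We use three lower bounds.

\begin{enumerate}[(H1)]
\item (Amoroso--David \cite[Th\'eor\`eme 1.6]{AD}) For every $k$ there are $c(k),\kappa(k)>0$ such that multiplicatively independent $\alpha_1,\ldots,\alpha_k$ in a number field of degree $D$ satisfy
\[
h(\alpha_1)\cdots h(\alpha_k)\ge c(k)D^{-1}(\log 3D)^{-\kappa(k)}.
\]
\item (Amoroso--Zannier \cite{AZ}) If $\alpha\ne0$ is not a root of unity and $D=[\Qab(\alpha):\Qab]$, then $h(\alpha)\gg D^{-1}(\log 2D)^{-13}$. Here $\Qab$ is the maximal abelian extension of $\QQ$.
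\item (Dobrowolski \cite{Do}) If $g\in\ZZ[X]$ is monic and irreducible of degree $d$, and is neither $X$ nor cyclotomic, then $\log M(g)\gg(\log 2d)^{-3}$.
\end{enumerate}

\subsection{Properties of primitive groups}
Let $G$ be a primitive permutation group of degree $m$. Fact (G2) depends on the classification of finite simple groups.

\begin{enumerate}[(G1)]
\item (O'Nan--Scott, see \cite[Chapter 4]{DM}) Either $G$ is almost simple, or it is contained in one of the following: the affine group of $\FF_p^d$; the group $\Sym(\Delta)\wr S_\ell$ acting on $\Delta^\ell$; or the group $T^\ell.(\Out T\times S_\ell)$ acting on the $|T|^{\ell-1}$ cosets of the diagonal in $T^\ell$, with $T$ nonabelian simple. Here $\ell\ge2$.
\item (Liebeck \cite{Li}) If $G$ is almost simple and $|G|>m^9$, then its socle is either a classical group, or an alternating group $A_k$ acting on the subsets of a given size or on the partitions into parts of a given size.
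\item (Landazuri--Seitz \cite{LS}) There is an absolute $c>0$ such that, if $T$ is a simple classical group of dimension $d$ over $\FF_q$, every nontrivial complex projective representation of $T$ has dimension at least $q^{cd}$.
\item (Bochert, Babai; see \cite[Claim 1]{BK}) If $m$ is large and $G\not\ge A_m$, every nontrivial element of $G$ moves at least $(\sqrt m-1)/2$ points.
\end{enumerate}

\section{Independent roots}\label{sec:roots}

\subsection{Permutations of lines}
The following lemma contains most of the group theory. A tuple of lines in a vector space is \emph{independent} if their sum is direct.

\begin{lemma}\label{lem:lines}
There is an absolute integer $k_0\ge10$ such that the following holds for every $B>0$ and all $m>m_0(B)$. Put $\Lambda=(\log m)^B$. Let $V$ be a vector space over $\QQ$ spanned by a set $\Omega$ of $m$ lines, and let $\Gamma\le\GL(V)$ be a finite group which permutes $\Omega$ primitively. Assume that
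\begin{equation}\label{eq:orbits}
\text{the orbit of every independent $k$-tuple, $k\le k_0$, has size at least }m^k/\Lambda.
\end{equation}
Then the image $G$ of $\Gamma$ in $\Sym(\Omega)$ contains $A_m$.
\end{lemma}

\begin{proof}
Suppose that $G\not\ge A_m$. We make three observations and then go through (G1).

First, let $r=\dim V$. By Minkowski's lemma $\Gamma$ embeds in $\GL_r(\FF_3)$, so $m\le3^{r^2}$ and $r\to\infty$ with $m$. In particular there are ten independent lines, and \eqref{eq:orbits} gives $|G|>m^9$.

Second, two distinct lines are independent. So for $\omega\in\Omega$,
\begin{equation}\label{eq:sub}
\text{every nonempty $G_\omega$-invariant subset of $\Omega\setminus\{\omega\}$ has size at least }m/\Lambda.
\end{equation}

Third, the stabiliser of a line acts on it by $\pm1$. We may therefore choose nonzero $v_\omega\in\omega$ such that $\Gamma$ permutes the vectors $\pm v_\omega$. Give $V\otimes\RR$ the inner product dual to the positive definite form $\varphi\mapsto\frac1m\sum_\omega\varphi(v_\omega)^2$. It is $\Gamma$-invariant, and $\frac1m\sum_\omega\langle x,v_\omega\rangle^2=|x|^2$ for all $x$. Summing over an orthonormal basis gives $|v_\omega|^2=r$. Hence the unit vectors $u_\omega=v_\omega/\sqrt r$ satisfy
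\begin{equation}\label{eq:frame}
\frac1m\sum_{\omega'\in\Omega}\langle u_\omega,u_{\omega'}\rangle^2=\frac1r\qquad\text{for every }\omega\in\Omega.
\end{equation}

\subsubsection*{Case 1: affine groups}
Identify $\Omega$ with $\FF_p^d$, and choose $a,b\in\Omega$ uniformly and independently. By \eqref{eq:frame}, each of the six inner products between $u_0,u_a,u_b,u_{a+b}$ has mean square $1/r$. So for some $a,b$ all six are at most $\sqrt{6/r}<1/3$ in absolute value. The Gram matrix is then invertible, and the four lines are independent. But an affine map is determined at $a+b$ by its values at $0,a,b$. The orbit of the quadruple thus has size at most $m^3$, contradicting \eqref{eq:orbits}.

\subsubsection*{Case 2: product and diagonal actions}
In $\Delta^\ell$, the points differing from $\omega$ in exactly one coordinate form a $G_\omega$-invariant set of size $O(\sqrt m\log m)$. This contradicts \eqref{eq:sub}. In a diagonal action with $\ell\ge3$, the same holds for the trivial coset $\omega$ and the at most $\ell|T|$ cosets represented by a tuple with exactly one nontrivial coordinate. If $\ell=2$, then $|G|\le2|T||\Aut T|\le2m^3$, because $T$ is generated by two elements. This contradicts $|G|>m^9$.

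\medskip
So $G$ is almost simple, and (G2) leaves two cases.

\subsubsection*{Case 3: alternating socle}
Here $k$ is large and $G\le S_k$ acts on subsets or partitions. The action is not the natural one, since $G\not\ge A_m$. The points other than $\omega$ obtained from $\omega$ by a transposition form a nonempty $G_\omega$-invariant set. For the action on pairs (or their complements) its size is $2(k-2)=O(\sqrt m)$. In the other actions its size is less than $k^2$, while $m\gg k^3$. Both contradict \eqref{eq:sub}.

\subsubsection*{Case 4: classical socle}
Let $T$ be the socle, of dimension $d$ over $\FF_q$. It is transitive on $\Omega$. Applying (G3) to the permutation representation, we get
\begin{equation}\label{eq:mq}
q^{cd}\le m\le|T|\le q^{2d^2}.
\end{equation}

We claim that also $r\ge q^{cd}$. The kernel $N$ of $\Gamma\to G$ acts on each line by a character, and grouping the lines by their characters gives a $G$-invariant partition of $\Omega$. By primitivity the characters are either all distinct or all equal. In the first case the lines are independent and $r=m$. In the second, $N$ consists of scalars, so $G$ embeds in $\mathrm{PGL}(V)$ and (G3) applies. This proves the claim.

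By \eqref{eq:mq}, $d\log q\gg\sqrt{\log m}$, so $\Lambda/r\to0$. For $\omega'\ne\omega$, the quantity $\langle u_\omega,u_{\omega'}\rangle^2$ is constant as $\omega'$ runs over a $G_\omega$-orbit. By \eqref{eq:sub} and \eqref{eq:frame} it is at most $\Lambda/r$. Consequently \emph{any} $k\le k_0$ distinct lines of $\Omega$ are independent.

The group $T$ contains a nontrivial element $t$ represented by a matrix $I+R$ with $R$ of rank at most $2$, for instance a long root element. There are at most $q^{8d}$ such matrices, even over $\FF_{q^2}$, and $|\Out T|\le q^{O(d)}$. So by \eqref{eq:mq} there is an absolute integer $s$ such that $t$ has at most $m^{s-1}$ conjugates in $G$. We take $k_0=\max(10,2s)$.

By (G4) we can choose $\omega_1,\ldots,\omega_s$ such that the $2s$ lines $\omega_i,t\omega_i$ are distinct, and hence independent. The image of this tuple under $g\in G$ is determined by $g\omega_1,\ldots,g\omega_s$ and $gtg^{-1}$. Its orbit therefore has size at most $m^{2s-1}$, contradicting \eqref{eq:orbits}.
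\end{proof}

\subsection{The Galois group}
We need to know when two roots are multiplicatively dependent.

\begin{lemma}\label{lem:pairs}
Let $f\in\ZZ[X]$ have degree $n>2$ and be irreducible over $\Qab$. Assume that $f$ is not a polynomial in $X^e$ for any $e\ge2$. Then either any two distinct roots of $f$ are multiplicatively independent, or $f$ is $\eps$-reciprocal for some $\eps=\pm1$ and the dependent pairs are exactly the pairs $\{\theta,\eps/\theta\}$.
\end{lemma}

\begin{proof}
The roots are neither zero nor roots of unity, so they all have the same positive Weil height. A relation $\theta^a\theta'^b=1$ therefore forces $|a|=|b|$. Thus a dependent pair satisfies $\theta'=\xi\theta$ or $\theta'=\xi/\theta$, with $\xi$ a root of unity.

If $\theta'=\xi\theta$, then $f(\xi X)\in\Qab[X]$ shares the root $\theta$ with $f$ and has the same constant term. Hence $f(\xi X)=f(X)$, and our assumption gives $\xi=1$. So the ratio of two distinct roots is never a root of unity.

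If $\theta'=\xi/\theta$, then $X^nf(\xi/X)$ is likewise a constant multiple of $f$. The set of roots is thus invariant under $z\mapsto\xi/z$, and by complex conjugation also under $z\mapsto\bar\xi/z$. By the previous paragraph $\xi=\bar\xi=\eps$ with $\eps=\pm1$, and only one of the two signs can occur. Since $n>2$, no root is fixed by $z\mapsto\eps/z$. So $f$ is a constant times a product of factors $X^2-tX+\eps$, and is therefore $\eps$-reciprocal.
\end{proof}

The next lemma deals with subgroups of $B_m$. A closely related analysis appears in \cite{HK}.

\begin{lemma}\label{lem:signs}
Let $m\ge8$, and let $G\le B_m$ be transitive on the $2m$ points, with image in $S_m$ containing $A_m$. Then either $G\ge B_m'$, or $G$ preserves a partition into two blocks of size $m$.
\end{lemma}

\begin{proof}
View $N=G\cap C_2^m$ as an $A_m$-invariant subspace of $\FF_2^m$. Suppose that it contains a nonconstant vector. Adding to this vector its image under a suitable $3$-cycle gives a vector of weight $2$. So $N$ contains the space $E$ of all vectors of even weight. The commutator subgroup of $G/E\le B_m/E\cong C_2\times S_m$ is $A_m$, and hence $G\ge B_m'$.

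Otherwise $N$ is trivial, or is generated by the central element that swaps every pair. Let $G_0\le G$ be the preimage of $A_m$. The stabiliser of a point in $G_0$ meets $N$ trivially and has index at most $2$ in the stabiliser of its pair. It therefore maps isomorphically onto $A_{m-1}$. By Schur's theorem the only nonsplit central extension of $A_m$ by $C_2$ is its double cover. That cover does not split over $A_{m-1}$, since double transpositions lift to elements of order $4$. Hence $G_0\cong N\times A_m$.

The commutator subgroup $G_0'\cong A_m$ is normal in $G$. In it the stabiliser of a pair is $A_{m-1}$, which must fix both points of the pair. So $G_0'$ has two orbits of size $m$, and $G$ permutes them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Assume that (iii) and (iv) fail, with $C$ a sufficiently large constant. Then $\theta$ is not a root of unity, since a cyclotomic field of degree $n>1$ has a quadratic subfield. Also $h(\theta)\le(\log n)/n$. By (H2), the field $\QQ(\theta)\cap\Qab$ has degree
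\[
n/[\Qab(\theta):\Qab]\ll(\log n)^{14}.
\]
As (iv) fails, this field is $\QQ$. So $f$ is irreducible over $\Qab$ and Lemma~\ref{lem:pairs} applies.

Let $V$ be the span of the roots in the $\QQ$-vector space $\overline\QQ^\times\otimes\QQ$, and let $\Omega$ be the set of lines spanned by the roots. Put $m=|\Omega|$. By Lemma~\ref{lem:pairs}, either $m=n$, or $f$ is $\eps$-reciprocal, $m=n/2$, and the lines correspond to the pairs $\{\theta,\eps/\theta\}$. The group $G_f$ acts linearly on $V$ and transitively on $\Omega$.

Take $k\le k_0$ independent lines, spanned by roots $\theta_1,\ldots,\theta_k$. These roots are multiplicatively independent. The orbit of $(\theta_1,\ldots,\theta_k)$ has size $D=[\QQ(\theta_1,\ldots,\theta_k):\QQ]\le n^k$, and (H1) gives
\[
\Big(\frac{\log n}{n}\Big)^k\ge\frac{c(k)}{D(\log 3n^k)^{\kappa(k)}}.
\]
The orbit of the tuple of lines has size at least $D/2^k$. Hence \eqref{eq:orbits} holds with $\Lambda=(\log m)^B$ for an absolute constant $B$.

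The action on $\Omega$ is primitive. Indeed, by the case $k=2$ of \eqref{eq:orbits}, a block with more than one element has at least $m/\Lambda$ elements. A nontrivial block system would thus have between $2$ and $\Lambda$ blocks, and the stabiliser of the block containing the line of $\theta$ would fix a subfield as in (iv).

By Lemma~\ref{lem:lines}, the image of $G_f$ in $\Sym(\Omega)$ contains $A_m$. If $m=n$, this is (i). If $m=n/2$, apply Lemma~\ref{lem:signs}. Its second alternative gives a quadratic subfield of $\QQ(\theta)$, which is excluded, so (ii) holds.
\end{proof}

\section{Polynomials of small Mahler measure}\label{sec:count}

\subsection{A subexponential count}
An integer polynomial whose coefficient vector has Euclidean norm $T$ has at most $T^2$ nonzero coefficients, so such polynomials are few. A polynomial of small Mahler measure may have very large coefficients. We show that it can be given a small norm by multiplying it by one of a short list of weights. Throughout this subsection $d$ is large, implied constants are absolute, and
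\[
\rho=d^{-1/(100d)},\qquad \Phi(d)=d\,\frac{(\log\log d)^2}{\log d}.
\]

\begin{lemma}\label{lem:weights}
There is a set $\mW$ of at most $e^{O(\Phi(d))}$ functions $W$, holomorphic in the unit disc and with $W(0)=1$, with the following property. For every nonzero $g\in\CC[X]$ of degree at most $d$, some $W\in\mW$ satisfies
\[
|g(x)W(x)|\le3M(g)\qquad\text{for all }|x|\le\rho.
\]
\end{lemma}

\begin{proof}
Let $|x|\le1$. We have $|x-\alpha|\le|1-\bar\alpha x|$ if $|\alpha|\le1$, and $|x-\alpha|=|\alpha||1-x/\alpha|$ if $|\alpha|>1$. Hence
\[
|g(x)|\le M(g)|P(x)|,\qquad P(x)=\prod_{i=1}^d(1-z_ix),
\]
for some points $z_i$ of the closed unit disc. We describe $P$ approximately by a few local moments of the $z_i$, as in the fast multipole method \cite{GR}.

Divide the closed disc into the annuli $2^{-s-1}<1-\rho|z|\le2^{-s}$, $s\ge0$. Since $1-\rho\asymp(\log d)/d$, only those with $2^s\ll d/\log d$ are nonempty. Using $O(1)$ concentric circles and $O(2^s)$ equally spaced rays, cut the $s$-th annulus into cells $Q$ of diameter at most $r_Q=2^{-s-2}$. The total number of cells is $J\asymp d/\log d$. Choose $w_Q\in Q$, and for $|x|\le\rho$ put
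\[
y_Q=\frac{r_Qx}{1-w_Qx}.
\]
Then $|y_Q|\le1/2$. Moreover $|1-w_Qx|\gg2^{-s}+|\arg(w_Qx)|$, so the cells of the $s$-th annulus contribute $O(s+1)$ to $\sum|y_Q|$. Therefore
\begin{equation}\label{eq:ysum}
\sum_Q|y_Q|\ll(\log d)^2.
\end{equation}

Let $n_Q$ be the number of points $z_i$ in $Q$, and put $\mu_{Q,k}=\sum_{z_i\in Q}((z_i-w_Q)/r_Q)^k$. Then $|\mu_{Q,k}|\le n_Q$, and
\[
P(x)=\prod_Q(1-w_Qx)^{n_Q}\exp\Big(-\sum_{k\ge1}\frac{\mu_{Q,k}\,y_Q^k}{k}\Big).
\]
Fix a square grid in $\CC$ of side $\eta=(\log d)^{-3}$. The \emph{signature} of $P$ consists of the numbers $n_Q$, and of the grid squares containing $\mu_{Q,k}$ for $1\le k\le K_Q=\lceil\log_2((n_Q+1)/\eta)\rceil$. If $P$ and $\tilde P$ have the same signature, then by \eqref{eq:ysum}, for $|x|\le\rho$,
\[
\log\Big|\frac{P(x)}{\tilde P(x)}\Big|\le\sum_Q\Big(2\eta\sum_{k\ge1}|y_Q|^k+2n_Q\sum_{k>K_Q}|y_Q|^k\Big)\le8\eta\sum_Q|y_Q|\le1.
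\]
So we may choose one $\tilde P$ for each signature, and let $\mW$ consist of the functions $1/\tilde P$.

It remains to count signatures. There are at most $\binom{d+J}{J}=e^{O(J\log\log d)}$ choices for the $n_Q$. Given these, each moment lies in one of $O((n_Q+1)^2/\eta^2)$ squares. The logarithm of the number of choices for all the squares is thus
\[
\ll\sum_Q\log^2\frac{n_Q+1}{\eta}\le J\log^2\frac{d/J+1}{\eta}\ll\Phi(d),
\]
by the concavity of $\log^2t$ for $t\ge e$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $F$ be a number field of degree $r\le\sqrt d$, with ring of integers $O_F$. Consider the polynomials $g\in O_F[X]$ of degree at most $d$ whose leading coefficient is a nonzero rational integer and which satisfy
\[
\prod_{\sigma:F\to\CC}M(g^\sigma)\le d^{2r/5}.
\]
Their number is at most $e^{O(r\Phi(d))}$.
\end{lemma}

\begin{proof}
For each $\sigma$, fix a weight $W_\sigma\in\mW$ for $g^\sigma$, and a power of two $T_\sigma$ with $M(g^\sigma)\le T_\sigma<2M(g^\sigma)$. Since $1\le M(g^\sigma)\le d^r$, there are $e^{O(r\Phi(d))}$ choices for these data. We bound the number of $g$ with given data.

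Put $T=(\prod_\sigma T_\sigma)^{1/r}\le2d^{2/5}$, and give $\CC^r$ the norm
\[
\|b\|^2=\frac1r\sum_\sigma\frac{|b_\sigma|^2}{T_\sigma^2}.
\]
Embed $O_F$ in $\CC^r$ by the maps $\sigma$. A nonzero $\delta\in O_F$ has $\prod_\sigma|\sigma\delta|\ge1$, so $\|\delta\|\ge1/T$ by the inequality of arithmetic and geometric means.

Write $g=\sum g_jX^j$ and $g^\sigma W_\sigma=\sum_jb_{j,\sigma}x^j$, and let $b_j=(b_{j,\sigma})_\sigma\in\CC^r$. Parseval's identity on the circle $|x|=\rho$ gives
\[
\sum_{j=0}^d\|b_j\|^2\le9\rho^{-2d}=9d^{1/50}.
\]
Hence the integers $e_j=\lfloor4T\|b_j\|\rfloor$ satisfy
\[
\sum_{j=0}^de_j\le\sum_{j=0}^de_j^2\le144\,T^2d^{1/50}\le d^{5/6}.
\]
There are at most $(d+2)^{d^{5/6}}$ such sequences. Fix one.

Since $W_\sigma(0)=1$, the vector $b_j-g_j$ is determined by $g_0,\ldots,g_{j-1}$. Given these coefficients, $g_j$ therefore lies in a known ball of radius $(e_j+1)/(4T)$. The points of $O_F$ are $1/T$-separated. So there is at most one choice for $g_j$ if $e_j=0$, and by comparing volumes at most $(1+e_j)^{2r}\le\exp(2re_j)$ choices if $e_j\ge1$. The number of $g$ with given data is thus $\exp(O(rd^{5/6}\log d))$, which suffices.
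\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $H=n^{1/10}$. Each $f$ in question has $M(f)\le H\sqrt{n+1}\le n$. By Theorem~\ref{thm:structure}, it is enough to count those $f$ for which $K=\QQ(\theta)$ has a subfield $F$ of degree $r$ with $2\le r\le(\log n)^C$.

There are few possible fields $F$. The discriminant $D_K$ divides $\disc f$, also when $f$ is not monic \cite{BM}. So Mahler's inequality \cite{Ma} gives
\[
|D_F|^{n/r}\le|D_K|\le|\disc f|\le n^nM(f)^{2n-2}\le n^{3n},
\]
that is, $|D_F|\le n^{3r}$. By Minkowski's theorem, as in the usual proof of Hermite's finiteness theorem, $F$ is generated by an algebraic integer all of whose conjugates are $O(2^r|D_F|^{1/2})$. Counting its possible minimal polynomials, we see that there are at most $\exp(O(r^3\log n))=\exp((\log n)^{O(1)})$ fields $F$.

Fix $F$. Let $a$ be the leading coefficient of $f$, and let $g$ be $a$ times the monic minimal polynomial of $\theta$ over $F$. It has degree $d=n/r$, and by Gauss's lemma its coefficients lie in $O_F$. We have $\prod_\sigma g^\sigma=a^{r-1}f$, so $g$ determines $f$. Since $r\ge2$,
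\[
\Big(\prod_\sigma M(g^\sigma)\Big)^{1/r}=|a|^{1-1/r}M(f)^{1/r}\le H(n+1)^{1/4}\le d^{2/5}.
\]
By Lemma~\ref{lem:count} there are at most $e^{O(r\Phi(n/r))}=e^{O(\Phi(n))}$ such $g$. Summing over $F$ proves the theorem.
\end{proof}

\subsection{The symmetric families}
Fix $\mA$ with $L=|\mA|\ge2$, and put $m=\lfloor n/2\rfloor$. Let $\mathcal P$ be the set of polynomials \eqref{eq:model} with $\zeta_0\ne0$. For even $n$, let $\mathcal R_+$, $\mathcal R_-$ and $\mathcal E$ be the subsets of reciprocal polynomials, of skew-reciprocal polynomials, and of polynomials in $X^2$.

\begin{lemma}\label{lem:irred}
Let $f$ be uniform in one of the following sets: $\mathcal P$; $\mathcal R_+$, if $1\in\mA$; $\mathcal R_-$, if $1\in\mA=-\mA$; or $\mathcal E$, if $0\in\mA$. Then $f$ is irreducible with probability tending to $1$.
\end{lemma}

\begin{proof}
Let $H=\max_{a\in\mA}|a|$. After conditioning on some of the coefficients, we may write
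\[
f=f_0+\sum_{i=1}^{m-1}\chi_iv_i,
\]
where $f_0$ is fixed and the $\chi_i$ are independent and uniform in $\mA$. Here $v_i=X^{m+i}+\eps^iX^{m-i}$ for $\mathcal R_\eps$, and $v_i=X^{2i}$ for $\mathcal P$ and $\mathcal E$. If $f$ is reducible, it has a monic irreducible factor $g\ne X$, of degree $d<n$, with
\begin{equation}\label{eq:small}
M(g)\le M(f)^{1/2}\le H^{1/2}(n+1)^{1/4}.
\end{equation}
We take a union bound over such $g$.

A nontrivial combination of the $v_i$ with $i<d/2$ is a power of $X$ times a nonzero polynomial of degree less than $d$, so it is not divisible by $g$. On the event $g\mid f$, the corresponding $\chi_i$ are therefore determined by the others. Hence
\begin{equation}\label{eq:deg}
\PP(g\mid f)\le L^{1-d/2}.
\end{equation}

\subsubsection*{Case 1: $d\ge n^{7/10}$}
By \eqref{eq:small} we have $M(g)\le d^{2/5}$. Lemma~\ref{lem:count} with $F=\QQ$ leaves $e^{o(d)}$ possibilities for $g$ of degree $d$. By \eqref{eq:deg} their total contribution tends to $0$.

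\subsubsection*{Case 2: $g$ is cyclotomic}
Let $\xi$ be a root of $g$, of order $k$. The values $v_i(\xi)$ with $2k\mid i$ are equal and nonzero. The largest atom of the sum of the corresponding $\chi_i$ tends to $0$, so $\PP(g\mid f)\to0$ for each fixed $k$. The bounds \eqref{eq:deg} are summable over $k$. By dominated convergence the total contribution tends to $0$.

\subsubsection*{Case 3: $d<n^{7/10}$ and $g$ is not cyclotomic}
We follow Konyagin \cite{Ko}; see also \cite{BV,Kog}. Let $\alpha$ be a root of $g$. At most $\log_2d$ primes $p$ satisfy $\deg\alpha^p<d$ \cite{Do}. Indeed, for such a prime, $\alpha$ has a conjugate $\xi\alpha$ with $\xi$ of order $p$. So $\deg\alpha^{qp}$ is a proper divisor of $\deg\alpha^q$ whenever $p\nmid q$.

Choose a prime $p\in[(\log n)^5,2(\log n)^5]$ with $\deg\alpha^p=d$. By (H3), the minimal polynomial of $\alpha^p$ has Mahler measure $M(g)^p>2H\sqrt{n+1}$. So $\alpha^p$ is not a root of any nonzero integer polynomial of degree at most $n$ and height at most $2H$. A combination of the $v_i$ with $p\mid i$ is a power of $X$ times a polynomial in $X^p$. It follows that, on the event $g\mid f$, the $\chi_i$ with $p\mid i$ are determined by the others. Thus
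\[
\PP(g\mid f)\le L^{-\lfloor(m-1)/p\rfloor}\le\exp(-cn/(\log n)^5).
\]
Lemma~\ref{lem:count}, applied with the degree bound $\lceil n^{7/10}\rceil$, shows that there are at most $\exp(n^{7/10})$ such $g$. This case also contributes $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prob}]
There are $L^n$ polynomials \eqref{eq:model}. By Theorem~\ref{thm:count}, all but $e^{o(n)}$ of those in $\mT$ are $\eps$-reciprocal or are polynomials in some $X^e$ with $e\ge2$. At most $nL^{n/3}$ have $e\ge3$, and there are no polynomials in $X^e$ if $0\notin\mA$. This proves the statements for odd $n$.

Let $n=2m$. Then, up to $O(nL^{n/3})$ polynomials, $\mT$ is contained in $\mathcal R_+\cup\mathcal R_-\cup\mathcal E$. Conversely, every irreducible member of this union has an imprimitive Galois group, and so lies in $\mT$. The sizes of the three sets are as follows.
\begin{itemize}
\item $|\mathcal R_+|=L^m$, because $\zeta_m,\ldots,\zeta_{n-1}$ are free and determine the rest.
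\item $|\mathcal R_-|=L^m$ if $\mA=-\mA$. Otherwise $|\mathcal R_-|\le(1-1/L)^{\lfloor m/2\rfloor}L^m$, because $\zeta_{m+i}\in\mA\cap(-\mA)$ for odd $i<m$.
\item $|\mathcal E|=(L-1)L^{m-1}$ if $0\in\mA$, and otherwise $\mathcal E$ is empty.
\end{itemize}
Any two of the sets have $O(L^{m/2})$ elements in common. By Lemma~\ref{lem:irred}, only $o(L^m)$ members of the union are reducible. So $\mT$ consists of $(c_\mA+o(1))L^m$ polynomials.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pm}]
For these degrees $G_f\not\le A_n$ always, as observed by Entin (see \cite[\S4]{BK}). Indeed, $f$ reduces modulo $2$ to the separable polynomial $(X^{n+1}-1)/(X-1)$. So $G_f$ contains an element with the cycle type of multiplication by $2$ on the nonzero residues modulo $n+1$. Its sign is the Jacobi symbol $\big(\frac2{n+1}\big)=-1$. The event in the corollary is therefore $\mT$, and $c_\mA=2$.
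\end{proof}

\section{Remarks about the $A_n$ vs.\ $S_n$ problem}\label{sec:rem}

The height bounds above determine degrees of number fields only up to powers of $\log n$. They cannot detect an index of $2$, and for this reason Theorem~\ref{thm:count} does not distinguish between the two groups in (i), or between the five groups in (ii). I expect, but cannot prove, that Corollary~\ref{cor:pm} is typical.

\begin{conjecture*}
In the model \eqref{eq:model}, $\PP(G_f=A_n)=o(L^{-n/2})$.
\end{conjecture*}

This would be a precise form of the exponential decay suggested by the simulations in \cite[\S4]{BK}. By Theorem~\ref{thm:prob}, it would give $\PP(f\text{ is irreducible and }G_f\ne S_n)\sim c_\mA L^{-n/2}$ for all even $n$ whenever $1\in\mA$.

Finally, some exceptional set is necessary in Theorem~\ref{thm:count}. For $m\ge3$, the polynomial
\[
(X^m+X+1)^2+(X+1)^2=X^{2m}+2X^{m+1}+2X^m+2X^2+4X+2
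\]
is irreducible by Eisenstein's criterion and has none of the symmetries in (ii) and (iii). It factors over $\QQ(i)$, so its group is imprimitive. Our bound for the number of such exceptions is probably far from sharp.

\end{document}
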